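\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Deterministic Multi-Pass Streaming Complexity of\\ Minimum Vertex Cover in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether additional passes allow a streaming algorithm to beat the greedy $2$-approximation for Minimum Vertex Cover (MVC). Assadi, Jiang, and Xiang recently showed that one pass and $\Ot(n)$ space do not suffice. Their hard instances are bipartite, and on bipartite graphs the optimum can be estimated almost exactly in a constant number of passes. Their result therefore leaves the multi-pass problem for general graphs open.

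We settle this problem for deterministic algorithms. Any deterministic $(2-\delta)$-approximation with $p$ passes and $s$ bits of space must have $ps\ge n^{1+\Omega(\delta^5/\log\log n)}$. Hence one pass of greedy achieves the best constant ratio of any deterministic semi-streaming algorithm, even if the algorithm has $n^{o(1/\log\log n)}$ passes and unlimited time, and only has to estimate the size of the optimum. With polylogarithmically many passes, the optimal deterministic ratio is $2-(\log n)^{-\Theta(1)}$.

Two algorithms show the limits of this bound. A deterministic algorithm achieves ratio $2-\delta$ in $O(1/\delta^2)$ passes and $\Ot(n^{1+4\delta})$ space, so any polynomial amount of extra memory breaks the factor $2$. A randomized semi-streaming algorithm achieves ratio $2-2^{-O(\sqrt{\log\log n})}$ in $(\log n)^{o(1)}$ passes, which no deterministic semi-streaming algorithm can match with polylogarithmically many passes.
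\end{abstract}

\section{Introduction}

We study Minimum Vertex Cover (MVC) on general graphs in the multi-pass streaming model. The edges of an $n$-vertex graph $G$ arrive in an arbitrary order, and an algorithm with limited memory may read this sequence several times before it outputs a vertex cover. The algorithm is \emph{semi-streaming} if it uses $\Ot(n)$ bits~\cite{FKMSZ}. Running time is not restricted, so computational hardness results do not apply.

The endpoints of a greedy maximal matching give a deterministic $2$-approximation in one pass. Whether streaming algorithms can do better was asked in~\cite{ABBMS} and by Derakhshan, Ghasemi, and Rajaraman~\cite{DGR}. The latter gave a one-way protocol for $k$ parties with ratio $2-2^{1-k}+\epsilon$ and messages of $O_{k,\epsilon}(n)$ bits. Assadi, Jiang, and Xiang~\cite{AJX1,AJX2} then proved that no single-pass semi-streaming algorithm has a constant ratio below $2$, even on bipartite graphs.

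On bipartite graphs this hardness disappears with more passes. By K\H{o}nig's theorem, the deterministic matching algorithm of~\cite{ALT} estimates the optimum within $1+\epsilon$ in $O(1/\epsilon^2)$ passes. In general graphs a minimum cover can be twice as large as a maximum matching, so better matching algorithms do not help.

\begin{question}
Can a semi-streaming algorithm with many passes approximate MVC in general graphs within a constant factor smaller than $2$?
\end{question}

We show that for deterministic algorithms the answer is no, and that it becomes yes with $n^{1+\gamma}$ space for any constant $\gamma>0$.

\begin{theorem}\label{thm:main}
There are constants $c,\delta_0>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(i)] Let $(\log n)^{-1/7}\le\delta\le 1/2$. Every deterministic $p$-pass, $s$-bit algorithm that approximates MVC, or only its size, within a factor $2-\delta$ satisfies
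\[ p\cdot s\ \ge\ n^{1+c\delta^5/\log\log n}. \]
\item[(ii)] Let $2/\log n\le\delta\le\delta_0$. There is a deterministic $(2-\delta)$-approximation algorithm for MVC with $O(1/\delta^2)$ passes and $\Ot(n^{1+4\delta})$ bits of space.
\end{enumerate}
In particular, the best ratio of a deterministic semi-streaming algorithm with polylogarithmically many passes is $2-(\log n)^{-\Theta(1)}$.
\end{theorem}

We know of no earlier lower bound near the factor $2$ for more than one pass. We also know of no earlier algorithm, deterministic or randomized, with a constant ratio below $2$ on general graphs in $O(1)$ passes and $n^{2-\Omega(1)}$ space.

Part (i) also holds for zero-error randomized algorithms, which may report failure with probability $1/2$ but never give a wrong answer. It does not extend to bounded error throughout its range of $\delta$.

\begin{theorem}\label{thm:rand}
There is a randomized semi-streaming algorithm that makes $2^{O(\sqrt{\log\log n})}$ passes, always outputs a vertex cover, and with high probability has ratio $2-2^{-O(\sqrt{\log\log n})}$.
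\end{theorem}

By Theorem~\ref{thm:main}(i), a deterministic semi-streaming algorithm needs $2^{(\log n)^{1-o(1)}}$ passes to reach this ratio. We do not determine whether bounded-error semi-streaming algorithms can beat $2$ by a constant in polylogarithmically many passes. Both of our algorithms take exponential time, as one should expect from the computational hardness of beating $2$~\cite{KR,OAI}.

\paragraph*{Relation to communication complexity.}
We prove the lower bound for $k$ parties who share the edges as in~\cite{DGR}, but who may interact freely on a blackboard. The number of parties depends only on $\delta$. The bound is really about certificates: a transcript of near-linear length cannot certify that a typical graph in our construction needs almost all of its vertices in a cover. The graphs we have to tell apart are either bipartite after deleting a small fraction of the vertices, or have no independent set containing more than a small fraction of the vertices. This is the gap that Bansal and Khot~\cite{BK} showed to be hard under the unique games conjecture.

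\subsection{Our Techniques}

Section~\ref{sec:overview} outlines the lower bound and Section~\ref{sec:lower} proves it. Sections~\ref{sec:det} and~\ref{sec:rand} give the algorithms, and Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}.

The lower bound starts from a graph with no large independent set that nevertheless has $n^{\Omega(1/\log\log n)}$ candidate solutions. Each candidate contains almost half of the vertices, and each edge lies inside only constantly many candidates. We distribute the edges so that every party can repair every candidate by deleting a small set of vertices, with a separate set for each candidate. The whole graph has a large independent set if, for some candidate, the parties' sets almost coincide. Ruling this out costs $\Omega(n)$ bits for each candidate.

The deterministic algorithm is a converse to this construction. With $n^{1+O(1/t)}$ space it finds $t^2$ sets, each at least as large as a maximum independent set, such that every edge lies inside fewer than $t$ of them. A vote among a random half of these sets, with a margin of $t$, gives an independent set. The margin is comparable to the standard deviation of the vote, so a vertex that lies in about half of the sets wins with constant probability. The randomized algorithm runs this procedure on a random sample of the vertices, where it is affordable, and uses the result to lower the maximum degree.

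\subsection{Related Work}

The closest earlier results are those of~\cite{DGR} and~\cite{AJX1,AJX2}. The single-pass bound of~\cite{AJX2} holds for bounded-error algorithms, so it is incomparable to ours. Tang and Zhang~\cite{TZ} derived an online analogue of it. With unrestricted interaction, lower bounds are known for exact MVC~\cite{ACKP} and for approximating maximum independent set~\cite{HSSW,EGK}, but these do not give a gap near $2$ for vertex cover.

Deterministic and randomized single-pass algorithms have been separated for coloring~\cite{ACS} and for independent sets~\cite{Ye,Did}. Diddapur~\cite{Did} also packs many equality-like instances into one graph. The problem that we place in each candidate is a relative of the multiparty equality problems behind deterministic lower bounds for counting distinct elements~\cite{AMS,CK}.

Our base graph combines two known ideas. Joining nearly antipodal points, and bounding independent sets by concentration of measure, goes back to Borsuk graphs and to Bollob\'as and Erd\H{o}s~\cite{BE}. Using exponentially many nearly orthogonal directions on a grid is the idea behind the Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{FLN}, which were brought to streaming in~\cite{GKK}.

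Our algorithms use the standard merge-and-reduce method~\cite{BCEG}, and a form of the fingerprint argument of Kleitman and Winston~\cite{KW}. Repeatedly solving a problem on a sample of the violated edges has been used for matching~\cite{Assadi} and coloring~\cite{ASY}. The threshold rule in our vote is that of the extremal $t$-intersecting families~\cite{AK}, which Dinur and Safra~\cite{DS} used to prove hardness of MVC. The division of the vertices into three groups in Section~\ref{sec:det} resembles the one in~\cite{DDH,DGR}.

\subsection{Preliminaries}

Graphs are simple, and every pass presents each edge once, in the same order. In the \emph{blackboard model}, $k$ parties write bits that all of them can see, and the cost is the maximum total number of bits written. A deterministic protocol of cost $C$ has at most $2^C$ transcripts, and the inputs that lead to any one transcript form a product set. A $p$-pass, $s$-bit algorithm gives a protocol of cost at most $kps$ for a decision problem, since the parties can pass its memory from one to the next.

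Besides the usual Chernoff--Hoeffding bounds, we use the following facts.
\begin{enumerate}
\item[(F1)] If $X$ is a sum of independent indicators and $x\ge 6\E X$, then $\Pr[X\ge x]\le 2^{-x}$.
\item[(F2)] If $h$ is a function of $N$ independent variables, and changing one variable changes $h$ by at most $1$, then $\Pr[h\le \E h-u]\le e^{-2u^2/N}$ for $u\ge0$~\cite{McD}.
\item[(F3)] For the standard Gaussian measure $\gamma_d$ and measurable $A,B\subseteq\mathbb{R}^d$, we have $\gamma_d(A)\gamma_d(B)\le e^{-\operatorname{dist}(A,B)^2/4}$~\cite{Mau}.
\item[(F4)] (Berry--Esseen.) If $x_1,\dots,x_d$ are i.i.d.\ with mean $0$ and variance $\sigma^2$, then the distribution function of $\sum_i x_i/(\sigma\sqrt d)$ is within $\E|x_1|^3/(\sigma^3\sqrt d)$ of the standard normal distribution function $\Phi$.
\end{enumerate}

\noindent\textbf{Notation.} We write $\tau(G)$ and $\alpha(G)$ for the sizes of a minimum vertex cover and a maximum independent set. An edge is \emph{inside} a set if both of its endpoints belong to the set. The base of $\log$ is $2$, $\Ot$ hides fixed powers of $\log n$, and ``with high probability'' means with probability $1-n^{-\Omega(1)}$.

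\section{An Overview of the Lower Bound}\label{sec:overview}

For $0<\lambda\le 1/64$, put
\begin{equation}\label{eq:params}
R=2\sqrt{\ln(2/\lambda)}+1,\qquad t=\left\lceil \frac{R^2}{2\lambda^2}\right\rceil .
\end{equation}
All our instances come from the following graph, which we construct in Section~\ref{sec:technical}.

\begin{lemma}\label{lem:base}
Let $d\ge 25/\lambda^2$ and $m\ge\sqrt d$ be integers, and let $N=m^d$ and $D=\lfloor e^{d/(4t^2)}\rfloor$. There is a graph $K$ on a set $V$ of $N$ vertices, and for each $j\in[D]$ a pair of disjoint sets $S_j^+,S_j^-\subseteq V$, such that:
\begin{enumerate}
\item[(a)] Each of $S_j^+$ and $S_j^-$ has at least $(1/2-2\lambda)N$ vertices.
\item[(b)] For each edge $e$, the set $J(e)=\{j: e\text{ is inside }S_j^+\text{ or inside }S_j^-\}$ has size less than $t$.
\item[(c)] Every set of at least $2\lambda N$ vertices has an edge inside it.
\end{enumerate}
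\end{lemma}

One should think of $\lambda$ and $t$ as constants and of $D$ as $N^{\Theta(1/\log\log N)}$. As a warm-up, the lemma already shows that storing a sparse subgraph cannot certify a ratio below $2$.

\begin{proposition}\label{prop:warm}
We have $\tau(K)>(1-2\lambda)N$, but every subgraph $H$ of $K$ with at most $\lambda ND/t$ edges has $\tau(H)\le(1/2+3\lambda)N$.
\end{proposition}
\begin{proof}
The first claim is (c). By (b) and averaging, some $S_j^+$ has at most $\lambda N$ edges of $H$ inside it. Deleting one endpoint of each leaves an independent set of $H$ of size at least $(1/2-3\lambda)N$.
\end{proof}

\noindent\textbf{From Subgraphs to Messages.} A message need not consist of edges. A party who holds all of $K$ can simply announce that her graph has no large independent set. We must therefore split the edges so that no party can reject a candidate alone.

We give party $i$ a random set $X_{i,j}$ of about $\lambda N$ vertices for each $j$. She receives only those edges that, for every candidate $j$ containing them, have an endpoint in $X_{i,j}$. In her own graph, every candidate is then independent after a small deletion. By (b), she still receives each edge with probability at least $\lambda^t$. So a constant number of parties together receive almost all of $K$, and their union has no large independent set.

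To certify this, the parties must show for every $j$ that $\bigcup_i X_{i,j}$ is large. A transcript of $o(ND)$ bits reveals only $o(N)$ bits about the sets of some index $j$. By concentration of measure, it is then consistent with an input in which these sets almost coincide. A randomized protocol could estimate each union by sampling vertices, which is why the argument needs determinism or zero error.

\section{The $k$-Party Lower Bound}\label{sec:lower}

Fix $\lambda$, $t$, and the objects of Lemma~\ref{lem:base}, and let $k=\lceil\lambda^{-t-1}\rceil$.

\subsection{A $k$-Party Game}

\begin{definition}[Deletion Game]
Party $i\in[k]$ holds sets $X_{i,1},\dots,X_{i,D}\subseteq V$. They define the graph
\[ G_i=\{e\in E(K): e\cap X_{i,j}\neq\emptyset\text{ for every }j\in J(e)\}. \]
Let $G=\bigcup_i G_i$. The input is \emph{far} if $\alpha(G)<4\lambda N$. It is \emph{nearly bipartite} if $G$ has two disjoint independent sets, each of size at least $(1/2-4\lambda)N$. The parties must distinguish these two cases.
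\end{definition}

Let $\nu$ be the distribution of a subset of $V$ that contains each vertex independently with probability $\lambda$. The \emph{measure} of a set of inputs is its probability when all $kD$ sets $X_{i,j}$ are drawn independently from $\nu$.

\begin{lemma}\label{lem:far}
The far inputs have measure at least $1/2$.
\end{lemma}
\begin{proof}
Fix $A\subseteq V$ with $|A|\ge4\lambda N$, and a maximal matching $M$ of $K[A]$. By Lemma~\ref{lem:base}(c), fewer than $2\lambda N$ vertices of $A$ are unmatched, so $|M|\ge\lambda N$.

An edge $e\in M$ belongs to $G_i$ whenever a fixed endpoint of $e$ lies in $X_{i,j}$ for all $j\in J(e)$. By Lemma~\ref{lem:base}(b), this has probability at least $\lambda^t$. The events $e\in G_i$, for $e\in M$ and $i\in[k]$, are independent because the edges of $M$ are vertex-disjoint. Hence $A$ is independent in $G$ with probability at most
\[ (1-\lambda^t)^{k\lambda N}\le e^{-N}. \]
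A union bound over $A$ gives $2^Ne^{-N}\le1/2$.
\end{proof}

\begin{lemma}\label{lem:rectangle}
Let $\mathcal{A}_i$ be a set of inputs of party $i$. If $\mathcal{A}_1\times\dots\times\mathcal{A}_k$ has measure at least $2^{-\ell}$, where $\ell\le\lambda^2ND/k$, then it contains a nearly bipartite input.
\end{lemma}
\begin{proof}
Let $\mathcal{B}_{i,j}$ be the set of values that $X_{i,j}$ takes on $\mathcal{A}_i$. Since $\mathcal{A}_i\subseteq\prod_j\mathcal{B}_{i,j}$, we have $\prod_{i,j}\nu(\mathcal{B}_{i,j})\ge2^{-\ell}$. So we can fix an index $j$ with
\[ \sum_{i=1}^k\ln\frac1{\nu(\mathcal{B}_{i,j})}\le\frac{\ell}{D}. \]
For $X\subseteq V$, let $h_i(X)=\min_{Y\in\mathcal{B}_{i,j}}|Y\setminus X|$. Adding or removing one vertex changes $h_i$ by at most $1$, and $h_i$ is zero on $\mathcal{B}_{i,j}$. For $X\sim\nu$, (F2) therefore gives $\nu(\mathcal{B}_{i,j})\le\exp(-2(\E h_i)^2/N)$. By Cauchy--Schwarz,
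\[ \sum_{i=1}^k\E h_i\ \le\ \sum_{i=1}^k\sqrt{\frac N2\ln\frac1{\nu(\mathcal{B}_{i,j})}}\ \le\ \sqrt{\frac{kN\ell}{2D}}\ \le\ \lambda N . \]
Since $\E|X|=\lambda N$, some $X$ satisfies $|X|+\sum_ih_i(X)\le2\lambda N$.

For each $i$, choose an input in $\mathcal{A}_i$ with $|X_{i,j}\setminus X|=h_i(X)$. Together these choices form an input in the product set, and $Z=\bigcup_iX_{i,j}$ has at most $2\lambda N$ vertices. Every edge of $G$ inside $S_j^+$ or $S_j^-$ has an endpoint in $Z$. So $S_j^+\setminus Z$ and $S_j^-\setminus Z$ are disjoint independent sets, each of size at least $(1/2-4\lambda)N$.
\end{proof}

\begin{lemma}\label{lem:game}
Every deterministic or zero-error protocol for the Deletion Game has cost at least $\lambda^2ND/k-2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:far}, we can fix the random bits, if any, so that the protocol answers ``far'' on a set of measure at least $1/4$. It never gives this answer on a nearly bipartite input. If its cost is $C$, then some transcript with this answer has measure at least $2^{-C-2}$. The inputs of this transcript form a product set with no nearly bipartite input. Lemma~\ref{lem:rectangle} gives $C+2>\lambda^2ND/k$.
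\end{proof}

\subsection{The Reduction}

The graphs $G_i$ share edges, whereas a stream contains each edge once. We remove the repetitions with a blow-up and then choose the parameters.

\begin{lemma}\label{lem:lower}
There is a constant $c>0$ such that the following holds for all large $n$. Let $(\log n)^{-1/7}\le\delta\le1/2$, let $\lambda=\delta/32$, and define $t$ and $k$ as above. Suppose $k$ parties hold disjoint parts of the edge set of an $n$-vertex graph $\widehat G$. Then every deterministic or zero-error blackboard protocol that distinguishes $\tau(\widehat G)\ge\theta$ from $(2-\delta)\tau(\widehat G)<\theta$, for a suitable threshold $\theta$, has cost at least $k\cdot n^{1+c\delta^5/\log\log n}$.
\end{lemma}
\begin{proof}
Let $r=\lceil k/\lambda^2\rceil$. There is a coloring $\chi:[r]\times[r]\to[k]$ in which every product $P\times P'$ with $|P|,|P'|\ge4\lambda r$ contains all $k$ colors. Indeed, a uniformly random coloring fails with probability at most $4^rk\,e^{-16\lambda^2r^2/k}\le4^rk\,e^{-16r}<1$.

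Take $m=\lceil\sqrt{\log n}\,\rceil$, and let $d$ be the largest integer with $m^dr\le n$. Then $N=m^d>n/(mr)$. Writing $L_\delta=\log(1/\delta)$, we have
\[ t=\Theta(L_\delta/\delta^2),\qquad \log k,\ \log r=O(L_\delta^2/\delta^2). \]
In particular $r=n^{o(1)}$, so $\log n/\log\log n\le d\le\log n$ for large $n$. Thus $d\ge25/\lambda^2$ and $m\ge\sqrt d$, and Lemma~\ref{lem:base} applies.

Fix an order on $V$. The graph $\widehat G$ has vertex set $V\times[r]$, padded with isolated vertices. For each edge $xy$ of $G_i$ with $x<y$, party $i$ takes all edges $\{(x,a),(y,b)\}$ with $\chi(a,b)=i$. Different parties take different edges. Put $\theta=(1-8\lambda)Nr$.

If the input is nearly bipartite, the copies of an independent set of $G$ are independent in $\widehat G$. So $\tau(\widehat G)\le(1/2+4\lambda)Nr$, and
\[ (2-\delta)\tau(\widehat G)\le(2-32\lambda)(1/2+4\lambda)Nr<\theta . \]
If the input is far, let $I\subseteq V\times[r]$ be independent in $\widehat G$. Call $x\in V$ \emph{heavy} if $I$ contains at least $4\lambda r$ copies of $x$. By the choice of $\chi$, no edge of any $G_i$ joins two heavy vertices. Hence there are fewer than $4\lambda N$ heavy vertices, $|I|\le8\lambda Nr$, and $\tau(\widehat G)\ge\theta$.

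The protocol therefore solves the Deletion Game, and Lemma~\ref{lem:game} bounds its cost from below by $\lambda^2nD/(mrk)-2$. Finally,
\[ \log D=\Omega\!\left(\frac{\delta^4\log n}{L_\delta^2\log\log n}\right). \]
Since $\delta^6\log n\ge(\log n)^{1/7}$, each of $\log k$, $\log r$, $\log m$, and $\log(1/\lambda)$ is $o(\log D)$. So the cost is at least $k\cdot n\sqrt D$ for large $n$. The claim follows from $L_\delta^2=O(1/\delta)$.
\end{proof}

\subsection{A Technical Lemma}\label{sec:technical}

\noindent\textbf{Proof of Lemma~\ref{lem:base}.}
Divide the cube $[-1/2,1/2]^d$ into $m^d$ equal subcubes, and let $V$ be the set of their centers. Note that $V=-V$. Two distinct points $x,y\in V$ are adjacent in $K$ if $\|x+y\|_2\le R$.

Choose unit vectors $g_1,\dots,g_D\in\{\pm1/\sqrt d\}^d$ with $|\ip{g_i}{g_j}|\le1/t$ for all $i\ne j$. They exist because a random pair violates this bound with probability at most $2e^{-d/(2t^2)}$, and $2\binom D2e^{-d/(2t^2)}<1$. Define
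\[ S_j^+=\{x\in V:\ip{x}{g_j}>\lambda\},\qquad S_j^-=-S_j^+ . \]

\emph{Property (a).} The coordinates of a uniform point $x\in V$ are independent, symmetric, and at most $1/2$ in absolute value. Their variance is $\sigma^2=(1-m^{-2})/12\ge1/16$. The error term in (F4) is therefore at most $1/(2\sigma\sqrt d)\le2/\sqrt d$, and
\[ \Pr\big[|\ip{x}{g_j}|\le\lambda\big]\le\frac{2\lambda}{\sigma\sqrt{2\pi}}+\frac4{\sqrt d}\le3.2\lambda+0.8\lambda=4\lambda . \]
The remaining points are divided equally between $S_j^+$ and $S_j^-$.

\emph{Property (b).} Let $e=xy$ be an edge, and suppose that $z=|J(e)|\ge t$. For each $j\in J(e)$ there is a sign $s_j$ with $\ip{x+y}{s_jg_j}>2\lambda$. Summing over $j$,
\[ 2\lambda z<\|x+y\|_2\,\Big\|\sum_{j\in J(e)}s_jg_j\Big\|_2\le R\sqrt{z+z^2/t}\le Rz\sqrt{2/t}. \]
This gives $t<R^2/(2\lambda^2)$, which contradicts~\eqref{eq:params}.

\emph{Property (c).} A set of at least $2\lambda N$ vertices contains disjoint sets $A_1,A_2$, each of size at least $\lfloor\lambda N\rfloor\ge\lambda N/2$. Let $Q_1$ and $Q_2$ be the unions of the subcubes centered at the points of $A_1$ and of $-A_2$. Both have volume at least $\lambda/2$.

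The map $z\mapsto(\Phi(z_i)-1/2)_{i\le d}$ sends $\gamma_d$ to the uniform measure on the cube, and it is $(2\pi)^{-1/2}$-Lipschitz. By (F3), the preimages of $Q_1$ and $Q_2$ are at distance at most $\sqrt{8\ln(2/\lambda)}$. So some point of $Q_1$ and some point of $Q_2$ are at distance less than $2\sqrt{\ln(2/\lambda)}$. Every point is within $\sqrt d/(2m)\le1/2$ of the center of its subcube. Hence there are $x\in A_1$ and $y\in A_2$ with $\|x+y\|_2\le R$. These points are distinct, so they are adjacent. \qed

\section{A Deterministic Upper Bound}\label{sec:det}

In this section and the next, $t\le\log n$ is a free integer parameter and $T=t^2$. We begin with a standard merge-and-reduce lemma, with a proof for completeness.

\begin{lemma}\label{lem:net}
Let $F$ be a stream of edges on a known set of $N\le n$ vertices, and let $\eta\in(0,1)$. In one deterministic pass and $\Ot(N/\eta^2)$ bits, we can store a set $H\subseteq F$ such that every vertex set with no edge of $H$ inside it has at most $\eta|F|$ edges of $F$ inside it.
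\end{lemma}
\begin{proof}
Let $h=\lceil2\log n\rceil$ and $\beta=\lceil h^2N/\eta^2\rceil$. We keep buffers $0,\dots,h$. Edges in buffer $\ell$ have weight $2^\ell$, and arriving edges enter buffer $0$. When buffer $\ell$ holds $2\beta$ edges, we pair them up, move one edge of each pair to buffer $\ell+1$, and discard the other.

For a random choice within each pair, the weight inside a fixed vertex set changes by more than $2^{\ell+1}\sqrt{\beta N}$ with probability at most $2e^{-2N}$. So some choice respects this bound for all $2^N$ vertex sets, and we find it by exhaustive search.

Buffer $\ell$ is emptied at most $|F|/(2^{\ell+1}\beta)$ times, and buffer $h$ never fills. The final weight inside any set therefore differs from its number of edges of $F$ by at most $h|F|\sqrt{N/\beta}\le\eta|F|$. Let $H$ be the final contents of the buffers.
\end{proof}

\begin{lemma}\label{lem:sets}
Let $U$ be a stored set of vertices and $\eta\in(0,1)$. In $T$ deterministic passes and $\Ot(|U|/\eta^2)$ bits, we can find sets $S_1,\dots,S_T\subseteq U$, each of size at least $\alpha(G[U])$, such that at most $(T\eta)^t\,|E(G[U])|$ edges are inside $t$ or more of them.
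\end{lemma}
\begin{proof}
For $0\le r<t$, let $E_{i,r}$ be the set of edges of $G[U]$ that are inside exactly $r$ of $S_1,\dots,S_{i-1}$. In pass $i$, apply Lemma~\ref{lem:net} to each $E_{i,r}$ in parallel. Let $S_i$ be a maximum independent set of the graph on $U$ formed by all edges stored in this pass. This graph is a subgraph of $G[U]$, so $|S_i|\ge\alpha(G[U])$.

Let $m_r$ be the number of edges of $G[U]$ inside at least $r$ of the $T$ sets. For $r<t$, an edge counted by $m_{r+1}$ belongs to $E_{i,r}$ and is inside $S_i$ for some $i$. For each $i$ there are at most $\eta|E_{i,r}|\le\eta m_r$ such edges. Thus $m_{r+1}\le T\eta\,m_r$, and the lemma follows.
\end{proof}

Given sets $S_1,\dots,S_T$, let $a_v$ be the fraction of them that contain $v$.

\begin{lemma}[Voting]\label{lem:vote}
There are constants $c_0>0$ and $t_0$ such that, for $t\ge t_0$, the sets $S_1,\dots,S_T$ determine a distribution over vertex sets $Q$ with the following properties.
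\begin{enumerate}
\item[(a)] Any two vertices of $Q$ lie together in at least $t$ of the sets $S_i$.
\item[(b)] If $a_v\ge1/2-4/t$, then $\Pr[v\in Q]\ge c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma_{iv}=1$ if $v\in S_i$, and $\sigma_{iv}=-1$ otherwise. Choose independent uniform bits $\xi_1,\dots,\xi_T\in\{0,1\}$, and let
\[ Q=\Big\{v:\sum_i\xi_i\sigma_{iv}>t\Big\}. \]
The sum $\sigma_{iu}+\sigma_{iv}$ equals $2$ if $u,v\in S_i$, and is at most $0$ otherwise. If $u,v\in Q$, then $\sum_i\xi_i(\sigma_{iu}+\sigma_{iv})>2t$, which proves (a).

For (b), the sum $\sum_i\xi_i\sigma_{iv}$ equals $(T(2a_v-1)+W)/2$, where $W$ is a sum of $T$ independent uniform signs. Since $T(2a_v-1)\ge-8t$, we have $v\in Q$ whenever $W>10t=10\sqrt T$. By (F4), this has probability at least $c_0=\Phi(-10)/2$ once $t$ is large.
\end{proof}

From now on we take $t_0$ to be an integer with $t_0\ge5/c_0$.

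\begin{lemma}\label{lem:upper}
For $t_0\le t\le\log n$, there is a deterministic $(2-2/t)$-approximation algorithm for MVC with $t^2$ passes and $\Ot(n^{1+4/t})$ bits of space.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sets} to the whole vertex set with $\eta=n^{-2/t}/T$. Then $(T\eta)^t|E(G)|<1$, so every edge $uv$ is inside fewer than $t$ of the sets. In particular $a_u+a_v<1+1/t$. The bound on the sizes of the sets gives $\sum_v(1-a_v)\le\tau(G)$.

Call $v$ \emph{low} if $a_v<1/2-1/t$, \emph{high} if $a_v>1/2+2/t$, and \emph{middle} otherwise. Let $C$ consist of the low vertices and the middle vertices outside $Q$. All neighbors of a high vertex are low, and $Q$ is independent by Lemma~\ref{lem:vote}(a). So $C$ is a vertex cover for every outcome of $Q$.

We claim that $\Pr[v\in C]\le(2-2/t)(1-a_v)$ for every $v$. For a high vertex the left side is $0$. For a low vertex the right side is at least $(2-2/t)(1/2+1/t)\ge1$. For a middle vertex, Lemma~\ref{lem:vote}(b) gives
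\[ \Pr[v\in C]\le1-c_0\le1-5/t\le(2-2/t)(1/2-2/t)\le(2-2/t)(1-a_v). \]
Hence $\E|C|\le(2-2/t)\tau(G)$. The algorithm tries all values of $\xi$, which needs no further pass, and outputs the smallest $C$.
\end{proof}

\section{An Upper Bound for the Randomized Case}\label{sec:rand}

Throughout this section $n$ is large and $t=2^{\lceil\sqrt{\log\log n}\rceil}$. The main step lowers the maximum degree while keeping a constant fraction of the vertices.

\begin{lemma}\label{lem:degree}
There is a constant $c_1\in(0,1)$ with the following property. Let $P$ be a set of $N$ vertices, and let $M$ be a stored perfect matching of $G[P]$. Suppose that $G[P]$ has maximum degree at most $\Delta$, where $\log^{10}n\le\Delta\le N$. In $t^2+3$ passes and $\Ot(N)$ bits, we can find $P'\subseteq P$ such that $G[P']$ has maximum degree at most $\Delta^{2/t}\log^3n$. If $\alpha(G[P])\ge(1-1/t)N/2$, then $|P'|\ge c_1N$ with high probability.
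\end{lemma}
\begin{proof}
Let $q=\Delta^{-2/t}$ and $\mu=qN$, so that $\mu\ge\sqrt N\ge\log^5n$. Sample each edge of $M$ independently with probability $q$, and let $U$ be the set of endpoints of the sampled edges. If $|U|>1.1\mu$, return the empty set.

For the analysis, assume the bound on $\alpha(G[P])$. A fixed maximum independent set misses at most a $1/t$ fraction of the edges of $M$. By Chernoff bounds, with high probability
\[ 0.9\mu\le|U|\le1.1\mu\qquad\text{and}\qquad\alpha(G[U])\ge(1/2-1/t)|U| . \]

\emph{An independent set in the sample.} Apply Lemma~\ref{lem:sets} to $U$ with $\eta=\Delta^{-1/t}/(2T)$. This takes $\Ot(\mu\Delta^{2/t})=\Ot(N)$ bits. Call an edge \emph{bad} if it is inside at least $t$ of the sets. There are at most $2^{-t}|U|$ bad edges, and we store them in one more pass.

Define the \emph{slack} of a sampled edge $uv\in M$ to be $1+1/t-a_u-a_v$. It is at least $-1$, and it is nonnegative unless the edge is bad. Since $\sum_{v\in U}a_v\ge(1/2-1/t)|U|$, the slacks sum to at most $3|U|/(2t)$. So the slacks of the sampled edges that are not bad sum to at most $2|U|/t$, and at most $|U|/4$ of them exceed $8/t$. Therefore at least $|U|/5$ sampled edges have $a_u+a_v\ge1-7/t$. Each of these has an endpoint $v$ with $a_v\ge1/2-4/t$.

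Take the largest outcome $Q\subseteq U$ of Lemma~\ref{lem:vote}, which has at least $c_0|U|/5$ vertices. Delete the endpoints of all bad edges from it. The remaining set $F$ is independent in $G$, and $|F|\ge\gamma\mu$ for $\gamma=c_0/7$.

\emph{Extending it to $P$.} Let $\Delta'=q^{-1}\log^3n$. For $Y\subseteq P$, define
\begin{align*}
C(Y)&=\{v\in P: v\text{ has no neighbor in }Y\},\\
P(Y)&=\{v\in C(Y): v\text{ has at most }\Delta'\text{ neighbors in }C(Y)\}.
\end{align*}
Let $F_0$ contain each vertex of $F$ independently with probability $\rho=\gamma/(100\log n)$. We compute $P'=P(F_0)$ in two passes. The degree bound holds by definition.

With high probability, $|F_0|\le4\rho\mu$, and every vertex with at least $3\rho^{-1}\ln n$ neighbors in $F$ has a neighbor in $F_0$. In that case
\[ \sum_{v\in F}\big|\{\text{neighbors of }v\text{ in }C(F_0)\}\big|\le3N\rho^{-1}\ln n=O(N\log^2n). \]
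So only $O(\mu/\log n)$ vertices of $F$ have more than $\Delta'$ neighbors in $C(F_0)$. Since $F$ is independent, $F\subseteq C(F_0)$. It follows that $|P'\cap U|\ge\gamma\mu/2$.

It remains to pass from $|P'\cap U|$ to $|P'|$. Put $c_1=\gamma/24$, and fix a set $Y\subseteq P$ with $|Y|\le4\rho\mu$ and $|P(Y)|<c_1N$. The set $P(Y)$ does not depend on the sample, and the expected number of sampled edges that meet it is at most $c_1\mu$. For $|P(Y)\cap U|\ge\gamma\mu/2$ to hold, at least $\gamma\mu/4=6c_1\mu$ sampled edges must meet it. By (F1), this has probability at most $2^{-\gamma\mu/4}$. There are at most $(n+1)^{4\rho\mu}\le2^{0.08\gamma\mu}$ choices of $Y$. So with high probability this happens for none of them, and then $|P'|\ge c_1N$.
\end{proof}

Define
\[ L=\left\lceil\frac{\log\log n}{\log(t/2)}\right\rceil=O\big(\sqrt{\log\log n}\big),\qquad b=\frac{(c_1/2)^L}{8t}=2^{-O(\sqrt{\log\log n})}. \]

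\begin{lemma}\label{lem:indep}
Given a stored vertex set $A$, we can find an independent set $I'\subseteq A$ in $O(Lt^2)$ passes and $\Ot(n)$ bits. If $\alpha(G[A])\ge(1/2-b)|A|$, then $|I'|\ge b|A|$ with high probability.
\end{lemma}
\begin{proof}
Let $I$ be a maximum independent set of $G[A]$, and assume $|I|\ge(1/2-b)|A|$. We work in rounds $j=0,\dots,L$, starting from $A_0=A$ and $\Delta_0=n$. Round $j$ starts with a set $A_j\subseteq A$ such that $G[A_j]$ has maximum degree at most $\Delta_j$ and $|A_j|\ge(c_1/2)^j|A|$. If this size bound ever fails, we return the empty set. Note that it implies $b|A|\le|A_j|/(8t)$.

In one pass, compute maximal matchings of $G[A_j]$ and of $G[A\setminus A_j]$. If either leaves at least $b|A|$ vertices unmatched, return those vertices. Otherwise $|I\setminus A_j|\le(|A\setminus A_j|+b|A|)/2$, and so $|I\cap A_j|\ge|A_j|/2-3b|A|/2$. Let $P$ be the set of matched vertices of $A_j$. Then $|P|\ge|A_j|-b|A|\ge|A_j|/2$, and
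\[ |I\cap P|\ge|P|/2-2b|A|\ge(1-1/t)|P|/2 . \]

Let $\Delta=\min(\Delta_j,|P|)$. If $\Delta<\log^{10}n$, store $G[P]$ and return a maximum independent set of it. Its size is at least $|P|/4\ge b|A|$. Otherwise apply Lemma~\ref{lem:degree}, and set $A_{j+1}=P'$ and $\Delta_{j+1}=\Delta_j^{2/t}\log^3n$. With high probability, the size bound holds for $A_{j+1}$.

By induction, $\log\Delta_j\le(2/t)^j\log n+6\log\log n$. So $\Delta_L<\log^{10}n$, and the algorithm stops by round $L$. The independence of the output and the bounds on passes and space do not depend on the assumption about $I$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:rand}.}
Let $\kappa=\lceil8/b\rceil$ and $\delta=b/(\kappa+1)=2^{-O(\sqrt{\log\log n})}$. In the first pass, compute a maximal matching $M$. Let $V_M$ be the set of its endpoints and $W$ the set of all other vertices. In the second pass, greedily choose a maximal set of edges between $V_M$ and $W$ in which each vertex of $V_M$ has degree at most $1$ and each vertex of $W$ has degree at most $\kappa$.

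Let $B\subseteq V_M$ and $Y\subseteq W$ be the vertices that reach these limits. Every edge between $V_M$ and $W$ has an endpoint in $B\cup Y$, and $|Y|\le2|M|/\kappa\le b|M|/4$. Apply Lemma~\ref{lem:indep} to $A=V_M\setminus B$. Both $V_M$ and $(V_M\setminus I')\cup Y$ are vertex covers, and we output the smaller one.

If $\tau(G)\ge(1+\delta)|M|$, then $|V_M|\le(2-\delta)\tau(G)$. Otherwise, let $C$ be a minimum cover. It has at least $|M|$ vertices in $V_M$, so $|C\cap W|\le\delta|M|$. Also $|V_M\setminus C|\ge(1-\delta)|M|$. Each vertex of $B\setminus C$ has its chosen neighbor in $C\cap W$, so $|B\setminus C|\le\kappa\delta|M|$. Hence the independent set $A\setminus C$ has at least $(1-b)|M|$ vertices.

It follows that $|M|/2\le|A|\le2|M|$ and $\alpha(G[A])\ge(1/2-b)|A|$. With high probability $|I'|\ge b|M|/2$, and the output has size at most $(2-b/4)|M|\le(2-\delta)\tau(G)$. The number of passes is $O(Lt^2)=2^{O(\sqrt{\log\log n})}$. \qed

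\section{Proof of the Main Theorem}\label{sec:main}

\begin{theorem*}[Theorem~\ref{thm:main}, restated]
For large $n$ and $(\log n)^{-1/7}\le\delta\le1/2$, every deterministic $p$-pass, $s$-bit $(2-\delta)$-approximation of MVC or of its size has $ps\ge n^{1+c\delta^5/\log\log n}$. For $2/\log n\le\delta\le\delta_0$, ratio $2-\delta$ is achievable deterministically with $O(1/\delta^2)$ passes and $\Ot(n^{1+4\delta})$ bits. With $\Ot(n)$ bits and polylogarithmically many passes, the best deterministic ratio is $2-(\log n)^{-\Theta(1)}$.
\end{theorem*}
\begin{proof}
A $(2-\delta)$-approximation gives a number between $\tau$ and $(2-\delta)\tau$. Comparing this number with $\theta$ solves the problem of Lemma~\ref{lem:lower}. Simulating the algorithm on the concatenation of the parties' edges costs at most $kps$ bits, so $ps\ge n^{1+c\delta^5/\log\log n}$. The same argument applies to zero-error algorithms.

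For the upper bound, take $\delta_0=2/t_0$ and apply Lemma~\ref{lem:upper} with $t=\lfloor2/\delta\rfloor$. Then $t_0\le t\le\log n$, $2/t\ge\delta$, and $4/t\le4\delta$.

For the last claim, $\delta=\log\log n/\log n$ gives a semi-streaming algorithm with $O(\log^2n)$ passes. On the other hand, $\delta=(\log n)^{-1/7}$ forces $ps\ge n\cdot2^{c(\log n)^{2/7}/\log\log n}$, which exceeds $n$ times any fixed power of $\log n$.
\end{proof}

\end{document}
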